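\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\ff}{{\mathfrak f}}
\newcommand{\tD}{{\tilde D}}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\disc}{disc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conclusion}[theorem]{Conclusion}
\numberwithin{equation}{section}

\begin{document}

\title{Hyperbolic quintic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

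\begin{abstract}
We prove that there are smooth quintic surfaces in complex projective three-space which are hyperbolic in the sense of Kobayashi. They arise as small deformations of the elliptic quintic scroll. Together with earlier work, this shows that hyperbolic surfaces of degree $d$ exist exactly for $d\geq 5$. It also yields quintics over $\QQ$ without rational or elliptic curves.
\end{abstract}

\maketitle

\section{Introduction}

The search for hyperbolic surfaces in $\PP^3$ goes back to Kobayashi's book \cite{Kobayashi}. By a theorem of Brody \cite{Brody}, a compact complex manifold is hyperbolic precisely when every holomorphic map from $\CC$ to it is constant. This excludes surfaces of degree at most $4$, since they contain rational or elliptic curves \cite{MM}. The first examples, due to Brody and Green \cite{BG}, had degree at least $50$. After a long series of improvements, Duval reached degree $6$ in \cite{Duval}, and the work of Shiffman--Zaidenberg \cite{SZ} and Ciliberto--Zaidenberg \cite{CZ} covers all higher degrees. In large degree, even the very general surface is hyperbolic \cite{McQuillan,DEG,Paun}.

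For quintics, the known results concern algebraic curves. Xu proved that a very general quintic contains no rational or elliptic curve \cite{Xu}, and Coskun and Riedl showed that it is algebraically hyperbolic \cite{CR}. To the best of our knowledge, it has remained open whether a single quintic is hyperbolic. Our main result answers this question.

\begin{theorem}[existence]
\label{thm}
There is a smooth quintic surface in $\PP^3_\CC$ which is Kobayashi hyperbolic.
\end{theorem}

The examples lie close to a classical singular surface. Let $E\subset\PP^4$ be an elliptic normal curve of degree $5$ and $Q$ a smooth quadric containing $E$. The points of $Q$ parametrize lines in $\PP^3$, and those belonging to $E$ sweep out a quintic $X_0$, the \emph{elliptic quintic scroll} (see Section \ref{s:scroll}).

\begin{theorem}[deformations of the scroll]
\label{thm1}
Let $Q\supset E$ be very general, with scroll $X_0=\{F=0\}$. Then for a very general quintic form $G$ there is $t_0>0$ such that
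\[
X_t=\{F=tG\}\subset\PP^3
\]
is smooth and hyperbolic whenever $0<|t|<t_0$.
\end{theorem}

Combined with the results quoted above, this settles the existence problem in every degree:

\begin{corollary}[all degrees]
\label{cor:d}
There is a smooth hyperbolic surface of degree $d$ in $\PP^3_\CC$ if and only if $d\geq5$.
\end{corollary}

Theorems about very general surfaces give no information over number fields. Hyperbolicity, in contrast, is an open condition, and we obtain:

\begin{corollary}[rational coefficients]
\label{cor:Q}
There is a smooth hyperbolic quintic surface defined over $\QQ$. In particular, it contains no curve of geometric genus $0$ or $1$ over $\bar\QQ$.
\end{corollary}

We start from the deformation method of \cite{Duval,SZ}, which was applied to scrolls in \cite{CZ}: entire curves on $X_t$ produce an entire curve on $X_0$ as $t\to0$, and one tries to rule out this limit. For the elliptic quintic scroll there are three obstacles. The base $E$ is not hyperbolic, nor is the double curve, and finitely many rulings have only two points which the limit is forced to omit.

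We overcome the first two obstacles by a periodicity argument. The entire curves in question are encoded by patterns on a lattice, and each pattern is determined by its restriction to any half-plane. An observation from symbolic dynamics (Lemma \ref{lem:BL}) then makes the curves algebraic, so that they can be excluded by varying $Q$ and $G$. For the third obstacle, we show that an entire curve on $X_t$ which runs along an exceptional ruling must leave a neighbourhood of it at a definite speed. This yields a second limit curve, which cannot exist.

\begin{remark}
The proof gives no value for $t_0$ and hence no explicit equation. It shows that the hyperbolic quintics form a non-empty open set in the Euclidean topology. We do not prove that this set is dense.
\end{remark}

\subsection*{Notation and conventions}

We work over $\CC$. `Very general' means outside a countable union of proper algebraic subsets. We write $\DD_r(z)$ for the disc of radius $r$ about $z$, and $\DD_r=\DD_r(0)$. Derivatives of maps to $\PP^3$ are measured in the Fubini--Study metric. For $t\neq 0$ we put
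\[
M=-\log|t|.
\]
When dealing with sequences, we pass to subsequences freely and often drop the index $n$ from $t_n$ and the quantities depending on it. The letters $c,C$ denote positive constants which may change from line to line. Like the constants implied by $O(\cdot)$, they may depend on the sequence, but not on $n$.

\section{Entire curves and function theory}
\label{s:basics}

We use Brody's results in the following form.

\begin{theorem}[Brody \cite{Brody}]
\label{thm:Brody}
A smooth surface $X\subset\PP^3$ is hyperbolic unless there is a holomorphic map $f:\CC\to X$ with $\|f'\|\leq 1$ and $\|f'(0)\|=1$. Among the smooth surfaces of a given degree, hyperbolicity is open in the Euclidean topology.
\end{theorem}

We also need the rescaling lemma of Brody and Zalcman \cite{Brody,Zalcman}: if a sequence of holomorphic maps $f_n$ from a disc to a compact manifold is not normal, then suitable rescalings $f_n(z_n+r_nz)$ converge to a non-constant entire curve. Here $r_n\to0$, and the $z_n$ stay in a compact subset of the disc.

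The next lemma collects four classical facts.

\begin{lemma}
\label{lem:fct}
\begin{enumerate}
\item[(a)] If $\varphi$ is smooth on $\overline\DD_R$ and $|\partial\varphi/\partial\bar z|\leq\eta$, then $\varphi$ differs by at most $2\eta R$ from a holomorphic function on $\DD_R$.
\item[(b)] Let $\psi\geq0$ and let $\psi+C_0|z|^2$ be subharmonic on $\CC$. For $r\leq r'<R$,
\[
\sup_{\DD_{r'}}\psi\;\leq\;\sup_{\DD_r}\psi+\frac{\log(r'/r)}{\log(R/r)}\,\sup_{\DD_R}\psi+C_0R^2 .
\]
\item[(c)] For each $\eta>0$ there is $c>0$ with the following property. If $\varphi$ is holomorphic on $\DD_R$ with $|\varphi|\leq1$, and $|\varphi|\leq e^{-a}$ on a disc of radius $\eta R$ inside $\DD_{R/2}$, then $|\varphi|\leq e^{-ca}$ on $\DD_{R/2}$.
\item[(d)] Let $\Lambda\subset\CC$ be a lattice. A bounded holomorphic function on a half-plane is zero if it vanishes at all points of a coset of $\Lambda$ in that half-plane.
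\end{enumerate}
\end{lemma}

\begin{proof}
For (a), subtract the Cauchy transform of $\partial\varphi/\partial\bar z$. Part (b) is the three circles theorem and (c) is the two constants theorem. In (d) the zeroes violate the Blaschke condition.
\end{proof}

\begin{lemma}
\label{lem:normal}
Let $g_n$ be holomorphic on a disc about $0$, with $g_n(0)=0$. If $|g_n'|\leq C$ on $\{\operatorname{Re}g_n=0\}$, then a subsequence converges locally uniformly to a holomorphic function.
\end{lemma}

\begin{proof}
Otherwise some rescalings converge to a non-constant entire function $g$. Every zero of $\operatorname{Re}g$ is a limit of zeroes of the real parts of the rescalings. Since $r_n\to0$, the derivative $g'$ vanishes there. But $\{\operatorname{Re}g=0\}$ is non-empty and has no isolated points, a contradiction.
\end{proof}

The following is a special case of a theorem of Boyle and Lind \cite{BL}. We include the short proof.

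\begin{lemma}
\label{lem:BL}
Let $\Lambda\subset\CC$ be a lattice, $\mathcal A$ a finite set, and $\mathcal S\subset\mathcal A^\Lambda$ closed and translation invariant. Assume that two elements of $\mathcal S$ are equal as soon as they agree at all lattice points of some open half-plane. Then $\mathcal S$ is finite.
\end{lemma}

\begin{proof}
If $\mathcal S$ is infinite, there are $x_n\neq y_n$ in $\mathcal S$ which agree on $\Lambda\cap\DD_n$. Let $\lambda_n$ be a point of least modulus where they differ, and translate it to the origin. The translates differ at $0$ and agree on $\DD_{|\lambda_n|}(-\lambda_n)$. We may assume that they converge, and that $\lambda_n/|\lambda_n|$ does too. The limits differ at $0$ and agree on an open half-plane.
\end{proof}

\section{The elliptic quintic scroll}
\label{s:scroll}

\subsection{Secant lines}

Let $E\subset\PP^4$ be an elliptic normal quintic and $L=\OO_E(1)$. It is cut out by a $5$-dimensional space of quadratic forms, so every line meets it in length at most $2$. The symmetric square $T=\Sym^2E$ is ruled over $E$ by the sum map. We write $\ff$ for the fibre class of a ruled surface, and $C_a\cong E$ for the curve of pairs containing $a\in E$. Then $C_a^2=C_a.\ff=1$.

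Each point of $T$ spans a line in $\PP^4$. For a quadric $Q\supset E$, let $D\subset T$ be the scheme of those points whose line lies on $Q$, and let $\tD\subset E\times E$ be its preimage. The polar form of $Q$ gives a section of $L\boxtimes L$ which vanishes doubly on the diagonal $\Delta$, and $\tD$ is the residual divisor:
\begin{equation}
\label{eq:class}
\OO(\tD)\cong (L\boxtimes L)(-2\Delta).
\end{equation}
Hence $D.\ff=1$ and $D.C_a=3$, that is, $D\equiv C_a+2\ff$. By \cite[Ex.\ V.2.12]{Hartshorne}, $D$ is very ample and $D-\ff$ is base point free; also $h^0(D)=5$. No quadric contains all secant lines. Thus $Q\mapsto D$ identifies the quadrics through $E$ with the complete system $|D|$.

The general $Q$ is smooth. Indeed, Bertini's theorem applies outside $E$, and being singular at a given point of $E$ imposes three conditions. Likewise the general $D$ is smooth and transversal to the diagonal of $T$. It is then a section of $T$, hence an elliptic curve, and it meets the diagonal in a set $P$ of $10$ points. The double cover $\tD\to D$ is branched exactly at $P$, so $\tD$ is a smooth curve of genus $6$.

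\subsection{Singularities}

A smooth quadric $Q\subset\PP^4$ is a hyperplane section of the Grassmannian of lines in $\PP^3$. Thus every $a\in Q$ is a line $\ell_a\subset\PP^3$. For $p\in\PP^3$, the set $\lambda_p=\{a\mid p\in\ell_a\}$ is a line on $Q$, and this identifies $\PP^3$ with the scheme of lines on $Q$. Consider the ruled surface
\[
\Sigma=\{(a,p)\in E\times\PP^3\mid p\in\ell_a\}
\]
with its projections $\pi:\Sigma\to E$ and $\nu:\Sigma\to\PP^3$. We put $X_0=\nu(\Sigma)$ and call the lines $\ell_a$ with $a\in E$ the \emph{rulings}.

\begin{proposition}
\label{prop:sing}
For general $Q$, the surface $X_0$ is a quintic with normalization $\Sigma$. The curve $D$ embeds into $\PP^3$ as its singular locus, and $\tD$ embeds into $\Sigma$ as the conductor. In suitable local coordinates, $X_0$ is given by $xy=0$ along $D\setminus P$, and by $x^2=y^2w$ at the points of $P$ (the pinch points).
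\end{proposition}

\begin{proof}
The fibre of $\nu$ over $p$ is the scheme $\lambda_p\cap E$. So all fibres have length at most $2$, and $D$ is the Hilbert scheme of subschemes of length $2$ in the fibres. In particular $\nu$ is finite and birational onto its image, which has degree $\deg E=5$.

If a fibre consists of two points, then $X_0$ has two smooth sheets whose scheme-theoretic intersection is $D$. Since $D$ is smooth, they are transversal. At a non-reduced fibre, $\nu$ can be written as
\[
(u,y)\mapsto (x,y,w)=\bigl(u\,h(u^2,y),\,y,\,u^2\bigr).
\]
Here $D=\{h(w,y)=0\}$, and the diagonal is given by $w=0$. Transversality means $\partial h/\partial y\neq0$, so we may take $h=y$.
\end{proof}

Note that $\pi|_{\tD}$ is the first projection of $E\times E$. With $H=\nu^*\OO(1)$, adjunction gives
\begin{equation}
\label{eq:adj}
K_\Sigma+\tD\sim H,\qquad K_\Sigma\equiv-2H+5\ff,\qquad \tD\equiv 3H-5\ff .
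\end{equation}
Therefore $D\subset\PP^3$ has degree $H.\tD/2=5$.

\subsection{Special rulings}

The points of $D$ on the ruling $\ell_a$ are those of the divisor $D\cap C_a$ of degree $3$. Two rulings $\ell_a\neq\ell_b$ meet if and only if $\{a,b\}\in D$. We call $\ell_a$ \emph{tangent} if $D\cap C_a$ is not reduced, and \emph{torsal} if it contains a pinch point, necessarily $\{a,a\}$.

\begin{lemma}
\label{lem:rulings}
For general $Q$, no $D\cap C_a$ is a triple point, no ruling is both tangent and torsal, and the rulings which are tangent or torsal are pairwise disjoint.
\end{lemma}

\begin{proof}
For $a\neq b$, the restriction $H^0(T,D)\to H^0(C_a\cup C_b,D)$ is injective because $(D-C_a-C_b).\ff<0$. Both spaces have dimension $5$, so it is bijective. In particular, restriction to $C_a$ is surjective with kernel of dimension $2$.

For fixed $a$, only finitely many divisors in $|\OO_{C_a}(D)|$ violate one of the first two assertions. The offending sections of $\OO(D)$ thus form a set of dimension at most $3$, and at most $4$ when $a$ varies.

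For fixed $a\neq b$, only finitely many divisors in $|\OO_{C_a}(D)|$ contain $\{a,b\}$ and make $\ell_a$ tangent or torsal. The same holds on $C_b$. The offending sections form a set of dimension at most $2$, and again at most $4$ when $a,b$ vary.
\end{proof}

Now let $X_0=\{F=0\}$ and let $G$ be another quintic form. Put
\[
Z=D\cap\{G=0\}.
\]
By Castelnuovo's theorem (see \cite{GLP}), the quintics cut out the complete system $|\OO_D(5)|$. A \emph{special curve} is
\begin{itemize}
\item a tangent ruling, or
\item a torsal ruling, or
\item the union of the two rulings through a point of $Z$ (a \emph{pair}).
\end{itemize}

\begin{lemma}
\label{lem:Z}
For general $G$, the divisor $Z$ consists of $25$ distinct points outside $P$. The $25$ pairs are disjoint from each other and from the tangent and torsal rulings.
\end{lemma}

\begin{proof}
The general $Z$ is reduced and avoids any given finite set. For each $z\in D$, there are only finitely many $z'\neq z$ such that a ruling through $z$ meets or equals a ruling through $z'$. Containing such $z,z'$ imposes two conditions on $Z$, while $z$ has one parameter.
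\end{proof}

From now on, $Q$ and $G$ satisfy all the conditions of this section.

\subsection{Limit curves}

A \emph{Brody sequence} is a sequence of holomorphic maps
\[
f_n:\CC\to X_{t_n},\qquad \|f_n'\|\leq1,\qquad 0\neq t_n\to0 .
\]
Arbitrary translates $f_n(z_n+\cdot)$ form a Brody sequence again. Every Brody sequence has a subsequence which converges locally uniformly to a map $f:\CC\to X_0$. If $f$ is non-constant, we call it a \emph{limit curve}.

Let $B\to E$ be a connected unramified covering, possibly infinite. A holomorphic section of $\Sigma\times_EB\to B$ is \emph{admissible} if it meets the preimage of $\tD$ only at points lying over $Z\cup P$. We note that $\tD\to E$ is unramified at these points.

\begin{lemma}
\label{lem:cases}
Every limit curve $f$ is of one of the following types:
\begin{enumerate}
\item[(i)] after an affine change of parameter, $f$ lifts to an admissible section over the universal covering $\CC\to E$, with bounded derivative;
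\item[(ii)] $f$ is a universal covering of $D$;
\item[(iii)] $f$ maps into a special curve.
\end{enumerate}
\end{lemma}

\begin{proof}
A non-constant map from $\CC$ to an elliptic curve with bounded derivative is affine, by Liouville's theorem. This gives (ii) if $f(\CC)\subset D$.

Otherwise $f$ lifts to $\Sigma$. The lift has bounded derivative, for else rescaling would yield an entire curve in a fibre of $\nu$. Near a point of $D\setminus(Z\cup P)$, we can write $X_t=\{xy=t\}$. The functions $x\circ f_n$ and $y\circ f_n$ have no zeroes, so $f$ avoids this point by Hurwitz's theorem. If the lift projects non-trivially to $E$, we are in case (i). If not, $f$ maps into a ruling. Unless this ruling lies in a special curve, $f$ omits three of its points, contradicting Picard's theorem.
\end{proof}

\section{Outline of the proof of the main theorem}

By Theorem \ref{thm:Brody}, we have to show that there are no limit curves if $Q$ and $G$ are very general. The three types from Lemma \ref{lem:cases} are treated in turn:
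\begin{enumerate}
\item[Section \ref{s:hor}] shows that curves of type (i) are periodic (Proposition \ref{prop:per}), and that periodic ones do not exist (Lemmas \ref{lem:noZ}, \ref{lem:noP}).
\item[Section \ref{s:D}] attaches to a curve of type (ii) a bounded solution of a quadratic equation in the normal bundle of $D$ (Proposition \ref{prop:xi}). Such solutions are again periodic, and again do not exist (Proposition \ref{prop:noxi}).
\item[Section \ref{s:special}] produces from a curve of type (iii) a limit curve which is not of type (iii) (Proposition \ref{prop:special}).
\item[Section \ref{s:proofs}] deduces the results stated in the introduction.
\end{enumerate}

\section{Horizontal curves}
\label{s:hor}

\subsection{Periodicity}

Write $E=\CC/\Lambda$.

\begin{proposition}
\label{prop:per}
An admissible section over $\CC$ with bounded derivative is invariant under a sublattice of finite index in $\Lambda$.
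\end{proposition}

\begin{proof}
The closure $\mathcal K$ of the set of its $\Lambda$-translates is compact. No section maps into $\tD$, which has genus $6$. By Hurwitz's theorem, every $f\in\mathcal K$ is admissible, and its intersection multiplicity with $\tD$ at any given point of $\Sigma\times_E\CC$ is a locally constant function of $f$. The points over $Z\cup P$ form finitely many $\Lambda$-orbits. Recording the multiplicities therefore gives a continuous equivariant map
\[
\mathcal K\to\mathcal A^\Lambda
\]
for a finite set $\mathcal A$. We call the image of $f$ its pattern. By Lemma \ref{lem:BL}, it suffices to prove that $f_1,f_2\in\mathcal K$ are equal if their patterns agree on a half-plane; for then $\mathcal K$ is finite.

Write $\Sigma$ as the bundle of lines in a vector bundle $V$ of rank $2$. The trisection $\tD$ is defined by a binary cubic $\kappa\in H^0(\Sym^3V^\vee\otimes A)$ for some line bundle $A$. Its discriminant is a section of $A^4\otimes(\det V)^{-6}$ which vanishes exactly at the tangent rulings. There are such rulings since $\tD$ has genus $6$. If $f_i$ is locally spanned by $v_i$, then
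\[
\Theta=\disc(\kappa)\,\frac{(v_1\wedge v_2)^6}{\kappa(v_1)^2\,\kappa(v_2)^2}
\]
is a well-defined meromorphic function on $\CC$.

Suppose that $f_1,f_2$ meet $\tD$ at the same point with the same multiplicity $m$. Then $v_1\wedge v_2$ vanishes there to order at least $m$, so $\Theta$ has no pole. Hence $\Theta$ is holomorphic on a half-plane. Remove small discs of fixed radius about the points of $\CC$ whose rulings meet $Z\cup P$. By compactness of $\mathcal K$, the norms $\|\kappa(v_i)\|/\|v_i\|^3$ are bounded below on the complement. So $\Theta$ is bounded there, and by the maximum principle it is bounded on a half-plane. Finally $\Theta$ vanishes at all points over tangent rulings. Lemma \ref{lem:fct} (d) gives $\Theta=0$, that is, $f_1=f_2$.
\end{proof}

\subsection{Algebraic sections}

It remains to exclude admissible sections $\Gamma$ over the countably many finite unramified coverings $E'\to E$. Let $k$ be the degree of the covering and $h=H.\Gamma$. Adjunction and \eqref{eq:adj} give
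\begin{equation}
\label{eq:num}
\Gamma^2=2h-5k,\qquad \tD.\Gamma=3h-5k=\Gamma^2+h .
\end{equation}

\begin{lemma}
\label{lem:noZ}
Fix $Q$ and let $G$ be very general. Then $\Gamma$ meets $\tD$ only over $P$.
\end{lemma}

\begin{proof}
For fixed $E'$ and $h$, the pairs $(G,\Gamma)$ violating the assertion form a constructible set. Suppose that it dominates the space of forms. By generic smoothness, we can let $\Gamma$ depend holomorphically on $G$ in a small open set, with constant intersection multiplicities. Write $Z=\{z_1,\dots,z_{25}\}$, and let $n_i$ be the number of distinct points of $\Gamma\cap\tD$ over $z_i$. We may assume $n_1>0$. Clearly
\[
n_1\leq2k,\qquad \sum n_i\leq3h-5k .
\]

For $j\neq1$, move $z_1$ and $z_j$ in opposite directions on the elliptic curve $D$ and keep the other points fixed. This preserves the class of $Z$, so it is induced by a deformation of $G$. Consider the derivative of $\Gamma$, a section of its normal bundle. At an intersection point of multiplicity $m$, it vanishes to order at least $m$ if the point stays fixed, and to order exactly $m-1$ if the point moves. In particular it is non-zero, and $\Gamma^2\geq\tD.\Gamma-n_1-n_j$. By \eqref{eq:num},
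\[
n_1+n_j\geq h\qquad\text{for all } j\neq1 .
\]
It follows that $h\leq3h-5k$, so $h\geq 5k/2$ and $n_j\geq h-2k\geq h/5$. But then $\sum n_i\geq24h/5>3h$, a contradiction.
\end{proof}

To deal with the pinch points, we have to vary $Q$. Let $\pi_1,\pi_2:\tD\to E$ be the two projections. By \eqref{eq:class},
\begin{equation}
\label{eq:corr}
\pi_{1*}\pi_2^*[a]\sim L-2[a]\qquad(a\in E).
\end{equation}

\begin{lemma}
\label{lem:tors}
For very general $Q$, the line bundle $\eta=\pi_1^*L\otimes\pi_2^*L^{-1}$ on $\tD$ has infinite order.
\end{lemma}

\begin{proof}
Otherwise there is $r>0$ such that, by semicontinuity, $\eta^r$ has a non-zero section on the preimage of every member of $|D|$. We choose the member $\ff_b+D_1$, where $\ff_b$ is the fibre over a very general $b\in E$ and $D_1\in|D-\ff_b|$ is general. The curve $D_1$ is smooth, connected and transversal to the diagonal. So the preimage is reduced and connected, with two irreducible components. Both are symmetric, hence $\eta$ has degree $0$ on each, and $\eta^r$ must be trivial. However, on the component $\{(a,b-a)\}\cong E$, the class of $\eta$ is a constant minus $5b$. This has infinite order.
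\end{proof}

\begin{lemma}
\label{lem:noP}
For very general $Q$, there is no section $\Gamma$ which meets $\tD$ only over $P$.
\end{lemma}

\begin{proof}
Let $p_j=(a_j,a_j)$ be the ten points of $\tD$ over $P$. A section $\Gamma$ as in the statement defines a pattern, assigning a multiplicity to each of the $10k$ preimages of the $a_j$ in $E'$. The set of those $Q$ and patterns which come from a section is constructible. Since $Q$ is very general, all images of the pattern of $\Gamma$ under the monodromy in $Q$ come from sections as well.

The $a_j$ form a general hyperplane section of the diagonal of $T\subset|D|^\vee$. A small loop around a simply tangent hyperplane exchanges two of them, along with their preimages, and fixes the preimages of the other eight. Moreover, the monodromy is transitive on ordered pairs of preimages of distinct $a_i,a_j$, because the corresponding incidence variety is open in a projective bundle over an open subset of $E'\times E'$. Hence:
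\begin{itemize}
\item[$(*)$] any preimage of $a_i$ is exchanged with any preimage of $a_j\neq a_i$ by a monodromy element which fixes the preimages of the other eight points.
\end{itemize}
We also see that $a_i-a_j$ has infinite order.

The push-forward of $\Gamma$ to $\Sigma$ has class $kH+\pi^*A$ for some $A\in\operatorname{Pic}E$. If $\mu_j$ denotes the total multiplicity over $p_j$, then
\begin{equation}
\label{eq:abel}
kH+\pi_1^*A\sim\sum\mu_jp_j\qquad\text{on }\tD .
\end{equation}
The involution of $\tD$ preserves $H|_{\tD}$ and each $p_j$, so $\pi_1^*A\sim\pi_2^*A$. Applying $\pi_{1*}$ and \eqref{eq:corr}, we find $5A\sim(\deg A)L$. Thus $\eta^{\deg A}$ is trivial, and Lemma \ref{lem:tors} gives
\[
\deg A=0,\qquad 5A\sim0,\qquad \Gamma^2=h=5k,\qquad \sum\mu_j=10k .
\]
Now $5\sum\mu_jp_j\sim5kH$, and by $(*)$ the same holds with $\mu_i$ and $\mu_j$ exchanged. Pushing the difference forward to $E$ yields $5(\mu_i-\mu_j)(a_i-a_j)=0$. Hence $\mu_j=k$ for all $j$.

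Let $\Gamma'$ realize the image of the pattern of $\Gamma$ under an element as in $(*)$. The two sections are numerically equivalent, and their patterns agree over eight of the $p_j$. If $\Gamma'\neq\Gamma$, we would get $5k=\Gamma.\Gamma'\geq8k$. So the pattern is invariant under all these elements, and every multiplicity equals $1$. The same intersection argument now shows that $\Gamma$ is invariant under the deck transformations of $E'\to E$. We may therefore assume $k=1$.

Since $\sum p_j\sim K_{\tD}\sim H|_{\tD}$, relation \eqref{eq:abel} gives $3A\sim0$, hence $A\sim0$. Thus $\Gamma-\tD$ is the divisor of a rational $2$-form on $\Sigma$. Its residue along $\tD$ has divisor $\sum p_j$. So it is a non-zero multiple of the pull-back of the invariant form on $D$, which is $\pi_1^*\omega+\pi_2^*\omega$ for an invariant form $\omega$ on $E$. By the residue theorem on the rulings, the trace of the residue under $\pi_1$ is zero. But by \eqref{eq:corr}, the trace of $\pi_1^*\omega+\pi_2^*\omega$ is $3\omega-2\omega\neq0$.
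\end{proof}

\begin{conclusion}
\label{conc:i}
For very general $Q$ and $G$, there is no limit curve of type (i).
\end{conclusion}

\section{Curves in the double curve}
\label{s:D}

Let $N$ be the normal bundle of $D\subset\PP^3$. It is globally generated, of rank $2$ and degree $20$. The leading term of $F$ along $D$ is a quadratic form
\[
q:N\to\OO_D(5)
\]
which degenerates exactly at $P$.

\subsection{The distance from the double curve}

Choose forms $g_i$ of a common degree $e$ which generate the ideal sheaf $I_D$, and put $\rho(x)=(\sum|g_i(x)|^2)^{1/2}/\|x\|^e$. This is comparable to the distance from $D$. For a Brody sequence, define
\[
\psi_n=\max\bigl(0,\ \log(\rho\circ f_n)+M/2\bigr).
\]
Then $\psi_n\leq M/2+C$. Since $\|f_n'\|\leq1$, there is $C_0$ such that $\psi_n+C_0|z|^2$ is subharmonic. So Lemma \ref{lem:fct} (b) applies, with any centre.

\begin{lemma}
\label{lem:pinch}
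Let $f_n$ converge to a limit curve $f$ of type (ii), and let $f(z_0)\in P$. For every $\theta>0$, there are $r,C>0$ such that for large $n$
\[
\sup_{\DD_r(z_0)}\psi_n\;\leq\;\theta\sup_{\DD_1(z_0)}\psi_n+C .
\]
\end{lemma}

\begin{proof}
Near $f(z_0)$ we have $X_t=\{x^2-y^2w=t\gamma\}$ with a unit $\gamma$, and $D=\{x=y=0\}$. For large $n$, the function $w\circ f_n$ maps a neighbourhood of $z_0$ in $\DD_1(z_0)$ biholomorphically onto a fixed disc about $0$. Regard $x,y,\gamma$ as functions of $w$ along $f_n$, and put $\varphi(u)=x(u^2)+u\,y(u^2)$. Then $\varphi(u)\varphi(-u)=t\gamma(u^2)$, so
\[
\log|\varphi(u)|-\tfrac12\log|t\gamma(u^2)|
\]
is an odd harmonic function. It is bounded above, hence in absolute value, by $m+C$, where $m=\sup_{\DD_1(z_0)}\psi_n$. As it vanishes at $u=0$, it is at most $\theta(m+C)$ on a smaller disc depending only on $\theta$. Recovering $x$ and $y$ from the even and odd parts of $\varphi$, we get $|x|,|y|\leq C|t|^{1/2}e^{\theta m}$ there.
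\end{proof}

\begin{proposition}
\label{prop:xi}
If $f$ is a limit curve of type (ii), then $f^*N$ has a bounded holomorphic section $\xi$ with $q(\xi)=G$.
\end{proposition}

\begin{proof}
We proceed in four steps.

\emph{Step 1: $f_n$ stays close to $D$ on a large disc.} By Lemma \ref{lem:pinch} with $\theta=1/10$, we have $\psi_n\leq M/20+C$ on a fixed disc. Lemma \ref{lem:fct} (b) with $R=M^{1/3}$ gives $\psi_n\leq M/20+o(M)$ on the disc $\DD_{r_1}$ of radius $r_1=(\log M)^3$. Thus
\begin{equation}
\label{eq:close}
\rho\circ f_n\leq|t|^{2/5}\qquad\text{on }\DD_{r_1}.
\end{equation}

\emph{Step 2: $f_n$ does not slow down.} Extend an invariant form $\omega\neq 0$ on $D$ locally to holomorphic $1$-forms on $\PP^3$, and glue these by a partition of unity to a smooth form $\tilde\omega$ near $D$. Two local extensions differ by a section of $I_D\,\Omega^1+\OO\,dI_D$. By \eqref{eq:close} and Cauchy's estimate, the bounded function $\lambda_n=\tilde\omega(f_n')$ satisfies $\dbar\lambda_n=O(|t|^{2/5})$ on $\DD_{r_1-1}$. By Lemma \ref{lem:fct} (a), it differs by $o(1)$ from a bounded holomorphic function. With $r_2=(\log M)^2$, the Schwarz lemma gives
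\[
\lambda_n=\omega(f'(0))+o(1)\qquad\text{on }\DD_{2r_2}.
\]
Consequently, for any $z_n\in\DD_{r_2}$, the translates $f_n(z_n+\cdot)$ subconverge to a limit curve of type (ii).

\emph{Step 3: the $\psi_n$ are uniformly bounded on $\DD_{r_2/2}$.} If not, start at points of this disc where $\psi_n\to\infty$. As long as there is a point within distance $(\log M)^{1/2}$ where $\psi_n$ is more than twice as large, move to that point. This stops after $O(\log M)$ moves. We arrive at $z_n\in\DD_{r_2}$ with
\[
m_n=\psi_n(z_n)\to\infty,\qquad \psi_n\leq2m_n\quad\text{on }\DD_{(\log M)^{1/2}}(z_n).
\]
Translate $z_n$ to the origin. By Step 2 and Lemma \ref{lem:pinch} with $\theta=1/8$, we have $\psi_n\leq m_n/4+C$ on a fixed disc $\DD_r(z_0)$. Apply Lemma \ref{lem:fct} (b) with centre $z_0$, with $r'=|z_0|+r$, and with a fixed $R$ for which the quotient of logarithms is at most $1/8$. This gives $m_n\leq m_n/2+C$, which is absurd.

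\emph{Step 4: passage to the limit.} By Step 3, for every local section $g$ of $I_D$, the functions $(g\circ f_n)/\sqrt{t_n}$ are locally bounded. Along a subsequence they all converge. The limit is $\OO$-linear in $g$ and vanishes on $I_D^2$, so it defines a section $\xi$ of $f^*N$. This is bounded, again by Step 3. Dividing $F(f_n)=t_nG(f_n)$ by $t_n$, we obtain $q(\xi)=G$.
\end{proof}

\subsection{The quadratic equation}

\begin{proposition}
\label{prop:noxi}
For very general $G$, the equation $q(\xi)=G$ has no bounded holomorphic solution on the universal covering of $D$.
\end{proposition}

\begin{proof}
The solutions with $\|\xi\|\leq C$ form a compact set on which the lattice of deck transformations acts. At a point over $Z$, the zero of $G$ is simple, so $\xi$ does not vanish. It therefore lies on exactly one of the two isotropic lines of $q$. These choices form a pattern which depends continuously on $\xi$.

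Suppose that the patterns of $\xi_1,\xi_2$ agree on a half-plane. Then
\[
\disc(q)\,(\xi_1\wedge\xi_2)^2/G^2
\]
is a bounded holomorphic function on a half-plane which vanishes at all points over $P$. By Lemma \ref{lem:fct} (d) it is zero. Hence $\xi_2=\pm\xi_1$, and the patterns agree everywhere. By Lemma \ref{lem:BL}, our compact set is finite. So every bounded solution descends to a finite unramified covering $D'\to D$.

Suppose that for some $D'$ there is a solution $\xi\in H^0(D',N)$ for general $G$. The polar form of $q$ gives an exact sequence on $D'$,
\begin{equation}
\label{eq:ext}
0\to K\to N\xrightarrow{\;q(\xi,\,\cdot\,)\;}\OO(5)\to0 ,
\end{equation}
because $q(\xi)\neq0$ outside $Z$, while $\xi\neq0$ and $q$ is non-degenerate over $Z$. Here $K$ is the pull-back of $(\det N)(-5)$, which has degree $-5$ on $D$.

By generic smoothness, we can choose $(G,\xi)$ so that every element of $H^0(D,\OO(5))$ lifts to $H^0(D',N)$. By Serre duality, the class of \eqref{eq:ext} then annihilates the image of
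\[
H^0(D,\OO(5))\otimes H^0(D',K^{-1})\to H^0(D',K^{-1}(5)).
\]
This map is surjective. Indeed, the push-forward of $K^{-1}$ to $D$ is a sum of line bundles of degree $5$, and multiplication of sections is surjective for any two line bundles of degree $5$ on an elliptic curve \cite[Thm.\ 6]{Mumford}. Thus \eqref{eq:ext} splits. This is impossible, since $N$ is globally generated and $\deg K<0$.
\end{proof}

\begin{conclusion}
\label{conc:ii}
For very general $G$, there is no limit curve of type (ii).
\end{conclusion}

\section{Curves in the special rulings}
\label{s:special}

\begin{proposition}
\label{prop:special}
If there is a limit curve of type (iii), then there is also a limit curve which does not map into any special curve.
\end{proposition}

The proof occupies this section. We fix a special curve $S$. Its \emph{ends} are the points of $S\cap D$ outside $Z\cup P$. Each ruling in $S$ has exactly two ends. Near an end we use coordinates in which
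\[
X_t=\{xy=t\},\qquad S\subset\{y=0\}.
\]

\subsection{Coordinates along a special curve}
\label{ss:coord}

Let $\Sigma_S\subset\Sigma$ be the preimage of small discs about the one or two points of $E$ which correspond to $S$. On $\Sigma_S$ we define a function $w$, pulled back from $E$ and vanishing only over these points, and a meromorphic function $s$ for each ruling in $S$.

\subsubsection*{Tangent ruling}
Choose a fibre coordinate $\sigma$ and a coordinate $w$ on $E$ such that $\tD=\{\sigma=\infty\}\cup\{\sigma^2=w\}$. Put $s=\sigma^2-w$.

\subsubsection*{Torsal ruling}
Choose a fibre coordinate $s$ such that $\tD=\{s=0,1,\infty\}$, with the pinch point at $s=1$. Choose a coordinate $u$ on $E$ in which the involution of $\tD$ acts on $\{s=1\}$ by $u\mapsto-u$, and put $w=u^2$. Near the pinch point, the functions on $X_0$ are those on $\Sigma$ whose restriction to $\tD$ is even. So $x=u(s-1)$, $y=s-1$ and $w$ extend to local coordinates on $\PP^3$, in which
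\begin{equation}
\label{eq:torsal}
X_t=\{x^2-y^2w=t\gamma\},\qquad\gamma\text{ a unit}.
\end{equation}

\subsubsection*{Pair}
On the first component of $\Sigma_S$, choose a fibre coordinate $s$ such that $\tD=\{s=0,1,\infty\}$, with the point $z\in Z$ at $s=1$. Put $s=1$ on the second component. Define $s'$ symmetrically. Let $w$ be a coordinate on each of the two discs, such that the two functions agree along $D$ near $z$. Then $x=s-1$, $y=s'-1$ and $w$ extend to local coordinates on $\PP^3$ at $z$, in which
\begin{equation}
\label{eq:pair}
X_t=\{xy=t\gamma\},\qquad\gamma(0,0,w)\text{ has a simple zero at } w=0 .
\end{equation}

\medskip

At the other points of $S$, we also extend the functions locally from $\nu(\Sigma_S)$ to $\PP^3$. At an end $e$ of the ruling belonging to $s$, we arrange that
\[
s=x^{k_e}\cdot\text{unit},\qquad k_e\in\{1,-1,-2\}.
\]
The exponents at the two ends of a ruling have opposite signs. Where $s=1$ identically, we extend it by $1$. In the tangent case we keep the relation $s=\sigma^2-w$. To do so, we use it to define $w$ at the end with $s=0$, and to define $s$ elsewhere; at the end with $s=\infty$ we take $\sigma=x^{-1}\cdot\text{unit}$.

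Now glue finitely many of these extensions by a partition of unity which is constant near each point of $S\cap D$. This gives functions $\tilde w,\tilde s,\tilde\sigma$ on a neighbourhood of $S$ in $\PP^3$. Where the gluing takes place, the extensions differ by multiples of $F$. Hence we have
\begin{equation}
\label{eq:dbar}
\dbar\tilde w,\quad\dbar\log\tilde s,\quad\dbar\tilde\sigma,\quad\tilde\sigma^2-\tilde w-\tilde s\;=\;O(|t|)\qquad\text{on }X_t .
\end{equation}
Moreover, for $t\neq0$ the function $\tilde s$ has neither zeroes nor poles on $X_t$.

\subsection{The tube}

For each end $e$, using the function $\tilde s$ of its ruling, put
\[
v_e=-M-\frac1{k_e}\log|\tilde s|\qquad\text{on }X_t .
\]
Near $e$, the function $\exp v_e$ is $|y|$ times a positive continuous function independent of $t$. Elsewhere $v_e\leq-M+C$.

Let $U$ be a small neighbourhood of $S$ in $\PP^3$ whose closure meets no other special curve. At every point of $X_0\cap\partial U$, either $\tilde w\neq0$, or the point is near an end and $y\neq0$. So for small $\varepsilon>0$ and all small $t$, the \emph{tube}
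\[
\mathcal T_t=\{p\in X_t\cap U\;\mid\;|\tilde w|<\varepsilon,\ \ v_e<\log\varepsilon\ \text{ for all ends } e\}
\]
stays away from $\partial U$. On the tube, $\bigl|\log|\tilde s|\bigr|\leq2M$.

Let $f_n$ converge to a limit curve $f$ in a ruling $\ell\subset S$. From now on, $s$ denotes the function belonging to $\ell$. After a translation, $f(0)\notin D$ and $f'(0)\neq0$. Let $R$ be the largest radius, at most $M^2$, such that
\[
f_n(\DD_R)\subset\mathcal T_t .
\]
Then $R\to\infty$. By \eqref{eq:dbar} and Lemma \ref{lem:fct} (a), there are holomorphic functions $w_n,g_n$ on $\DD_R$ with
\[
w_n=\tilde w\circ f_n+O(|t|R),\qquad g_n=\log(\tilde s\circ f_n)+O(|t|R).
\]
We choose the logarithm so that $g_n(0)$ is bounded. Since $|\operatorname{Re}g_n|\leq2M+1$, we have $|g_n'(0)|\leq CM/R$. On the other hand, $g_n'(0)$ has a non-zero limit. Therefore
\begin{equation}
\label{eq:R}
R\leq CM .
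\end{equation}
In particular, $f_n$ maps some point of $\partial\DD_R$ to the boundary of the tube.

\begin{lemma}
\label{lem:tau}
There is $\delta>0$ such that, along a subsequence, $g_n$ maps a domain in $\DD_{R/4}$ biholomorphically onto $\DD_{\delta R}$, with $c\leq|g_n'|\leq C$ on this domain.
\end{lemma}

\begin{proof}
Let $z\in\DD_{R-1}$ satisfy $\operatorname{Re}g_n(z)=\operatorname{Re}g_n(0)$. Then $f_n(z)$ has distance at least $c$ from the zeroes and poles of $\tilde s$. So $\operatorname{Re}g_n$ is bounded on a disc of fixed radius about $z$, and $|g_n'(z)|\leq C$. By Lemma \ref{lem:normal}, the functions $(g_n(R\zeta)-g_n(0))/R$ subconverge on $\DD_1$. The limit has non-zero derivative at $0$, which gives the lemma.
\end{proof}

\subsection{Exponential closeness}

\begin{lemma}
\label{lem:small}
We have $|w_n|\leq e^{-cR}$ on $\DD_{R/2}$.
\end{lemma}

\begin{proof}
We use $\tau=g_n\in\DD_{\delta R}$ as a coordinate. The derivative of $f_n$ with respect to $\tau$ is bounded. By \eqref{eq:R} we may assume $\delta R\leq M/10$, and $M|t|^{1/2}\leq e^{-cR}$. In each case we will find a holomorphic function $\beta$ such that
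\begin{equation}
\label{eq:beta}
|\beta|\leq C\min\bigl(1,e^{-\operatorname{Re}\tau/2}\bigr)+Ce^{-cR}\qquad\text{on }\DD_{\delta R/2}
\end{equation}
and
\begin{equation}
\label{eq:beta2}
|w_n|\leq C|\beta|+Ce^{-cR}\qquad\text{on }\DD_{\delta R/2}\cap\{\operatorname{Re}\tau\leq0\}.
\end{equation}
This suffices. Indeed, Lemma \ref{lem:fct} (c) and \eqref{eq:beta} give $|\beta|\leq e^{-cR}$ on $\DD_{\delta R/4}$. By \eqref{eq:beta2} and Lemma \ref{lem:tau}, we get $|w_n|\leq e^{-cR}$ on a disc of radius $cR$ in the original coordinate. A second application of Lemma \ref{lem:fct} (c) then gives the assertion.

\subsubsection*{Tangent ruling}
We have $|e^\tau|\leq|t|^{-1/10}$. Correcting $\tilde\sigma\circ f_n$ by Lemma \ref{lem:fct} (a) and using \eqref{eq:dbar}, we obtain a holomorphic function $\sigma_n$ with
\[
\sigma_n^2=e^\tau+w_n+O(|t|^{1/2}).
\]
For a suitable sign, the function $\beta=\pm\sigma_n-e^{\tau/2}$ is $O(e^{-\operatorname{Re}\tau/2})$ where $\operatorname{Re}\tau\geq2$. It is bounded elsewhere, so \eqref{eq:beta} holds. The identity $w_n=\beta(\beta+2e^{\tau/2})+O(|t|^{1/2})$ gives \eqref{eq:beta2}.

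\subsubsection*{Torsal ruling or pair}
Let $\tau_j$ run through $2\pi i\ZZ\cap\DD_{3\delta R/4}$.

\begin{claim}
\label{claim}
$w_n(\tau_j)=O(|t|^{1/2})$, uniformly in $j$.
\end{claim}

On a circle of small fixed radius about $\tau_j$, the function $\tilde s\circ f_n$ is close to $1$ but bounded away from it. As $\varepsilon$ is small, $f_n$ maps this circle close to the point $s=1$ of $\ell$. By the bound on the derivative, the same holds for the disc inside. So \eqref{eq:torsal} or \eqref{eq:pair} is valid on this disc, and all coordinates have bounded derivatives with respect to $\tau$. The function $s-1$ has a zero $\tau_j'=\tau_j+O(|t|M)$, where its derivative is close to $1$. We evaluate at $\tau_j'$.

In \eqref{eq:torsal} we have $y=0$, so $|x|$ is comparable to $|t|^{1/2}$. Differentiating once gives $2xx'=t\gamma'$, hence $x'=O(|t|^{1/2})$. Differentiating twice gives
\[
2x'^2+2xx''-2y'^2w=t\gamma'',
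\]
hence $w=O(|t|^{1/2})$. In \eqref{eq:pair} we have $x=0$, so $\gamma=0$. Differentiating gives $x'y=t\gamma'$, hence $y=O(|t|)$, and therefore $w=O(|t|)$. This proves Claim \ref{claim}.

Now put
\[
\beta=\frac{w_n}{e^\tau-1}-\sum_j\frac{w_n(\tau_j)}{\tau-\tau_j}.
\]
This is holomorphic on $\DD_{3\delta R/4}$. Outside the discs $\DD_1(\tau_j)$, the sum is $O(M|t|^{1/2})$, so \eqref{eq:beta} holds there. Inside these discs it follows from the maximum principle. Multiplying by $e^\tau-1$ gives \eqref{eq:beta2}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:special}}

Let $z_n\in\partial\DD_R$ map to the boundary of the tube, and let $z_n'=(1-1/R)z_n$. There are two cases.

Suppose that $|\tilde w(f_n(z_n))|=\varepsilon$. We have $|w_n|\leq\varepsilon+o(1)$ on $\DD_R$. Lemma \ref{lem:small} and the three circles theorem for the radii $R/2$, $R-1$ and $R$ give
\[
|\tilde w(f_n(z_n'))|\leq e^{-c}\varepsilon .
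\]

Suppose that $v_e(f_n(z_n))=\log\varepsilon$ for some end $e$. By \eqref{eq:dbar} and Lemma \ref{lem:fct} (a), the function $\log\varepsilon-v_e\circ f_n$ differs by $o(1)$ from a positive harmonic function on $\DD_R$. Its value at $0$ is $M+O(1)$. By Harnack's inequality and \eqref{eq:R}, its value at $z_n'$ is at least $(M-C)/2R-o(1)\geq c$. Thus
\[
\exp v_e(f_n(z_n'))\leq e^{-c}\varepsilon .
\]

In both cases, the distance between $f_n(z_n)$ and $f_n(z_n')$ is bounded below, while $|z_n-z_n'|=1$. Hence the translates $f_n(z_n+\cdot)$ subconverge to a non-constant map. This limit curve passes through a point of $X_0\cap\overline U$ where $\tilde w\neq0$, or which is near an end and has $y\neq0$. Such a point lies neither on $S$ nor on any other special curve. \qed

\section{Proofs of the main results}
\label{s:proofs}

\subsection{Proof of Theorems \ref{thm} and \ref{thm1}}

Let $Q$ and then $G$ be very general. Since $\{G=0\}$ is smooth, so is $X_t$ for all but finitely many $t$. Suppose that $X_{t_n}$ is not hyperbolic for a sequence $0\neq t_n\to0$. Theorem \ref{thm:Brody} gives a Brody sequence with $\|f_n'(0)\|=1$, hence a limit curve. By Lemma \ref{lem:cases} and Conclusions \ref{conc:i} and \ref{conc:ii}, every limit curve is of type (iii). This contradicts Proposition \ref{prop:special}. Theorem \ref{thm1} follows, and with it Theorem \ref{thm}. \qed

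\subsection{Proof of Corollary \ref{cor:d}}

Smooth surfaces of degree at most $3$ contain lines, and smooth quartics contain rational curves \cite{MM}. Degree $5$ is Theorem \ref{thm}, and the degrees $d\geq6$ are covered by \cite{Duval,CZ,SZ}. \qed

\subsection{Proof of Corollary \ref{cor:Q}}

Take $E\subset\PP^4$ defined over $\RR$, with a real point. Countably many proper algebraic subsets cannot cover the real points of a projective space, so we may choose a very general $Q$ over $\RR$. The sum map identifies $D$ with $E$ over $\RR$, so $Q$ contains a real line. Hence the scheme of lines on $Q$ is $\PP^3_\RR$, and $F$ can be taken real. Choosing $G$ and $t$ real as well, we get a smooth hyperbolic quintic over $\RR$. By Theorem \ref{thm:Brody}, every nearby quintic with rational coefficients is smooth and hyperbolic. Finally, a curve of geometric genus $0$ or $1$ is the target of a non-constant holomorphic map from $\CC$. \qed

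\end{document}
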